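\documentclass[12pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[framemethod=TikZ]{mdframed}
\usepackage{hyperref}
\mdfdefinestyle{Aux}{linecolor=gray!40!white,backgroundcolor=gray!9!white}
\mdfdefinestyle{Main}{linecolor=gray!40!white,backgroundcolor=blue!4!white}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbf X}
\newcommand{\Ra}{\mathfrak R}
\newcommand{\Ce}{\mathfrak C}
\newcommand{\Tr}{\mathfrak G}
\newcommand{\Lap}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\Sh}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\Res}{Res}
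\DeclareMathOperator{\area}{area}

\begin{document}
\title[Strongly once-reinforced random walks in the plane]{The Eden shape of strongly once-reinforced random walks in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that once-reinforced random walk (ORRW) on $\Z^2$ with large reinforcement $\beta$ follows exponential first-passage percolation for at least $\exp(\beta^c)$ steps. During this period the range has diameter of order $(n/\beta)^{1/3}$ and is close to the Eden limit shape, and the local times form a cone. If the reinforcement grows like a large power of $\log n$, this holds almost surely for all large $n$, and the walk is recurrent.

For fixed large $\beta$ we also show that the expected range is at most $Cn^{2/3}+n\exp(-\beta^c)$ for every $n$, and that ORRW is recurrent on ladders of width up to $\exp(\beta^c)$. Recurrence on $\Z^2$ for fixed $\beta$ remains open.
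\end{abstract}
\maketitle

\section{Introduction}
The Once-Reinforced Random Walk (ORRW) of Davis \cite{Dav90} gives weight one to the edges it has never crossed and weight $\beta$ to the others, and picks each step proportionally to these weights. Two conjectures concern strong reinforcement. Sidoravicius predicted that the walk on $\Z^d$ is recurrent when $\beta$ is large. Beffara \cite[Conjecture 7]{Bef11} predicted that on $\Z^2$ its range after $n$ steps then has size $n^{2/3}$, diameter $n^{1/3}$, and a deterministic limit shape. The same exponents appear in the physics literature \cite{OBHB00,FGP09}.

On trees the model is well understood \cite{DKL02,KS18,CKS20}. On ladders of width $k\ge3$, recurrence is known for $1<\beta<1+1/(k-2)$ by Sellke \cite{Sel06}. It is also known for $\beta\ge Ck^{40}$ by Kious, Schapira and Singh \cite{KSS21}, who completed an argument of Vervoort \cite{Ver02}.

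The results available on $\Z^d$ say that the walk spreads out. Collevecchio and Tarr\`es \cite{CT25} bounded the range from below by a multiple of $n^{d/(d+2)}$. Bou-Rabee and Peres \cite{BP26} improved this to the conjectured order $(n/\beta)^{d/(d+1)}$. Elboim and Kozma \cite{EK26} proved transience for $d\ge6$ and $\beta$ close to one. In the opposite direction, we know of no result which confines the walk on $\Z^2$ beyond times polynomial in $\beta$. Shape theorems have been proved for a growth model inspired by ORRW \cite{DGHS21}, and for walks whose drift towards the origin is prescribed in advance \cite{BNPS26}.

In Section~\ref{su:plane} we establish the conjectured picture on $\Z^2$ up to a stretched exponential time, and we identify the shape and the constants. We establish it for all times when the reinforcement grows polylogarithmically. In Section~\ref{su:ladder} we replace the condition $\beta\ge Ck^{40}$ on ladders by a polylogarithmic one. We do not prove either conjecture in its original form, where $\beta$ is fixed and $n\to\infty$.

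\subsection{Once-Reinforced Random Walks on the square lattice}\label{su:plane}
We use the parameter $a=1/\beta$ and the continuous time embedding of \cite{CT25}, and we allow $a$ to decrease. Fix $1\ge a_0\ge a_1\ge\dots>0$. The right-continuous process $\X=(X_t)_{t\ge0}$ starts at $0$. Its jump times are $\tau_1<\tau_2<\cdots$, and $\tau_0=0$. Put $a(t)=a_n$ for $t\in[\tau_n,\tau_{n+1})$. At time $t$ the process jumps at rate $1$ along each incident edge that it has already crossed, and at rate $a(t)$ along each other incident edge. The case $a_n\equiv a$ is the usual model ORRW($a$), with law $\P^{(a)}$.

Let $\Ra_t$ be the set of visited vertices and $\Ce_t$ the set of crossed edges. We call $\Tr_t=(\Ra_t,\Ce_t)$ the \emph{trace}. Define the weighted local time
\[
\lambda_t(x):=\int_0^t a(s)\mathbf 1_{\{X_s=x\}}\,\dd s .
\]
For ORRW($a$) this is $a$ times the usual local time.

Let $(\xi_e)$ be i.i.d.\ exponential(1) edge weights. Write $\xi(\pi)$ for the total weight of a path $\pi$, and $T(x)$ for the least weight of a path from $0$ to $x$. There is a deterministic norm $\|\cdot\|$ with $T(x)/\|x\|\to1$ almost surely (Theorem~\ref{th:CD}). Its unit ball $\Sh$ is the limit shape of the Eden, or Richardson, growth model. Set
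\[
A_n:=\sum_{j<n}a_j,\qquad r_n:=\Big(\frac{3A_n}{4\area(\Sh)}\Big)^{1/3}.
\]
Let $\mathcal A_n(\eps)$ be the event that
\[
(1-\eps)r_n\Sh\cap\Z^2\subset\Ra_{\tau_n}\subset(1+\eps)r_n\Sh
\quad\text{and}\quad
\sup_{x\in\Z^2}\big|\lambda_{\tau_n}(x)-(r_n-\|x\|)_+\big|\le\eps r_n .
\]
Our first result concerns constant reinforcement, for which $r_n$ is a constant times $(an)^{1/3}$. None of the numerical exponents below has been optimised.

\begin{mdframed}[style=Main]
\begin{theorem}\label{th:shape}
For every $\eps>0$ there is $C_\eps$ such that, for all $a\le 1/C_\eps$, ORRW($a$) on $\Z^2$ satisfies
\[
\P^{(a)}\Big(\mathcal A_n(\eps)\text{ holds for all } n \text{ with } C_\eps/a\le n\le\exp(a^{-1/60})\Big)\ge1-\eps .
\]
\end{theorem}
\end{mdframed}

A polylogarithmic growth of the reinforcement removes the time horizon.

\begin{mdframed}[style=Main]
\begin{theorem}\label{th:growing}
Suppose that $a_n\le(\log n)^{-60}$ for all large $n$, and that $\sum_na_n=\infty$. Then almost surely, for every $\eps>0$, the event $\mathcal A_n(\eps)$ holds for all large $n$. In particular every vertex of $\Z^2$ is visited infinitely often.
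\end{theorem}
\end{mdframed}

For $a_n\sim\frac12(\log n)^{-60}$, say, the range has size $n^{2/3+o(1)}$ and diameter $n^{1/3+o(1)}$. The next bound holds for constant reinforcement at all times. It matches the exponent of \cite{BP26}, up to a linear term with a stretched exponentially small coefficient.

\begin{mdframed}[style=Main]
\begin{theorem}\label{th:range}
There is $C$ such that, for all $a\le1/C$ and all $n\ge1$, ORRW($a$) on $\Z^2$ satisfies
\[
\E^{(a)}|\Ra_{\tau_n}|\le Cn^{2/3}+n\exp(-a^{-1/60}).
\]
\end{theorem}
\end{mdframed}

Theorem~\ref{th:shape} comes from a pathwise comparison with first-passage percolation, in which the local time at the origin plays the role of time. Let $|x|$ be the supremum norm, and put $\rho_t:=\max_{x\in\Ra_t}|x|$.

\begin{mdframed}[style=Main]
\begin{proposition}\label{pr:coupling}
For small $a$, ORRW($a$) on $\Z^2$ can be coupled with $(\xi_e)$ so that the following holds with probability at least $1-\exp(-a^{-1/60})$. For all $t$ with $\rho_t\le\exp(a^{-1/60})$,
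\begin{equation}\label{eq:compare}
\sup_{x\in\Z^2}\big|\lambda_t(x)-(\lambda_t(0)-T(x))_+\big|\le\delta,
\qquad
\max_{x\in\Ra_t}T(x)\le\lambda_t(0)+\delta,
\end{equation}
where $\delta=a^{1/4}(1+\rho_t)$.
\end{proposition}
\end{mdframed}

\subsection{Once-Reinforced Random Walks on ladders}\label{su:ladder}
Our estimates are local, and they hold whatever the walk does elsewhere. This allows us to use them on long ladders.

\begin{mdframed}[style=Main]
\begin{theorem}\label{th:ladder}
There is $C$ such that, for all $k\ge2$ and all $a\le(C\log k)^{-C}$, ORRW($a$) on $\Z\times\{0,\dots,k-1\}$ almost surely visits every vertex infinitely often.
\end{theorem}
\end{mdframed}

The theorem of \cite{KSS21} covers $\Z\times\Gamma$ for every finite connected graph $\Gamma$. Ours is restricted to ladders.

\subsection{The method}
If the walk mixes in its trace between two first crossings, then the next new edge is almost uniformly distributed. This idea is due to Vervoort and is made precise in \cite{KSS21}. It makes Eden growth the natural guess. In our regime, however, the trace is far larger than any power of $1/a$, and it changes a great many times before the walk can cross it.

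We follow instead the local time at the moving tip of a path. While the trace is fixed, increments of local time are harmonic on it, up to noise. Each edge that closes a cycle adds a dipole to this relation. Section~\ref{se:harm} shows that the dipoles are negligible as long as the effective resistances in the trace are polylogarithmic. Section~\ref{se:res} shows that the resistances then remain polylogarithmic: a tip behind a large resistance would share its local time with the thin path leading to it, and that path would become thick.

Some ingredients have precedents. The exponential clocks are a form of Rubin's construction \cite{Dav90} and of the exposure times in \cite{CT25}. A telescoping sum of rank-one updates is combined with the Cauchy--Schwarz inequality in \cite{BP26}, for exit times from increasing sets. Dynkin's formula for Green functions gives the conical local times in \cite{BNPS26}. The martingale in Section~\ref{se:ladder} goes back to \cite{Sel06,Ver02}.

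The method has two limits. Each dyadic scale contributes to the sum of the dipoles, and we exploit no cancellation between scales. This forces $a$ to be smaller than a power of $1/\log n$. We also use repeatedly that a planar cutoff function has bounded energy at every scale, so the proof does not cover $d\ge3$.

\section{Once-reinforced random walks and their local times}\label{se:local}
From now on $G$ is either $\Z^2$ or a ladder of width $k$. A \emph{box} is a set $B(x,r)=\{y\in G\colon|y-x|\le r\}$ with $r$ an integer. Paths are self-avoiding. The letters $C,c$ denote positive absolute constants, and $(\F_t)$ is the filtration of $\X$.

We construct $\X$ from the weights $\xi_e$ and from independent Poisson clocks, which govern the jumps along edges already crossed. The edge $e=\{u,v\}$ is first crossed when $\lambda_t(u)+\lambda_t(v)$ reaches $\xi_e$. By the memoryless property this gives the right rates. The \emph{parent} of a visited vertex $x\ne0$ is the vertex from which $x$ was first entered. A path is \emph{ancestral} if each of its vertices is the parent of the next one. By construction,
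\begin{equation}\label{eq:clock}
\begin{gathered}
\lambda_t(u)+\lambda_t(v)\le\xi_{\{u,v\}}\quad\text{as long as }\{u,v\}\notin\Ce_t,\\
\lambda_t(p)=\xi_{\{p,x\}}\quad\text{at the hitting time $t$ of $x$, if $p$ is the parent of $x$}.
\end{gathered}
\end{equation}

\begin{mdframed}[style=Aux]
\noindent\textbf{Parameters.} Fix $z\in G$ and integers $L,N$. We assume that $L$ exceeds a large absolute constant and that $1\le N\le{\rm e}^L$. On a ladder we also assume $N\le kL$. Set
\[
K:=L^2,\qquad H:=L^7,\qquad M:=L^9 .
\]
Let $\U:=B(z,C_1N)$, where $C_1=6C_0+4$ and $C_0$ is the constant in Lemma~\ref{le:boxes}. Let $\sigma$ be the hitting time of $\U$. An event is \emph{likely} if, on $\{\sigma<\infty\}$, its conditional probability given $\F_\sigma$ is at least $1-C{\rm e}^{-10L}$.
\end{mdframed}

Each time we show that an event is likely, we work on that event afterwards.

\begin{mdframed}[style=Aux]
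\begin{lemma}\label{le:weights}
It is likely that $\xi_e\le20L$ for all edges in $\U$, and that $\xi(\pi)\ge n/100$ for all paths $\pi$ in $\U$ with $n\ge10L$ steps. This does not require $N\le kL$.
\end{lemma}
\end{mdframed}
\begin{proof}
The weights of edges with both endpoints in $\U$ are not used up to time $\sigma$. Given $\F_\sigma$ they are therefore still i.i.d. A sum of $n$ of them is below $n/100$ with probability at most $(n/100)^n/n!\le({\rm e}/100)^n$. Since $4{\rm e}/100\le{\rm e}^{-2}$, the failure probability is at most $CN^2{\rm e}^{-20L}$.
\end{proof}

Let $\Lap_tF(x):=\sum_{y\colon\{x,y\}\in\Ce_t}(F(y)-F(x))$ be the Laplacian of the trace, and let $\Delta$ be the Laplacian of $G$. We write $\langle f,\dd\lambda_s\rangle:=f(X_s)a(s)\,\dd s$.

Let $t_*$ be a stopping time, and let $\bar a$ be a constant such that $a(t)\le\bar a$ for $t\ge t_*$. Let $(F_t)$ be an adapted, right-continuous, piecewise constant process of functions supported in $B(z,C_1N-1)$. Assume that $|F_t|\le U$ for a constant $U$, and that $F_t=0$ for $t<t_*$. We use the conventions $F_{0-}=0$ and $X_{0-}=0$.

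Put $Y_s=X_s$ if at time $s$ the walk jumps along an edge of $\Ce_{s-}$, and put $Y_s=X_{s-}$ otherwise. The quantity
\[
V_t:=\sum_{0\le s\le t}|F_s(X_s)-F_{s-}(Y_s)|
\]
collects the changes of $F_s(X_s)$ that are not due to jumps inside the trace.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:mart}
Let $0<\theta\le1/(2\bar aU)$ and $b>0$. With conditional probability at least $1-2{\rm e}^{-b}$ given $\F_\sigma$, for all $t$,
\[
\Big|\int_0^t\langle\Lap_sF_s,\dd\lambda_s\rangle\Big|
\le2\theta\bar aU\int_0^t\langle|\Lap_sF_s|,\dd\lambda_s\rangle+2\bar aV_t+\frac{b+2}\theta .
\]
\end{lemma}
\end{mdframed}
\begin{proof}
Let $\Phi_s=1\pm\theta a(s)F_s$, which takes values in $[1/2,3/2]$. Let $\Pi_t$ be the product of $\Phi_{s-}(X_s)/\Phi_{s-}(X_{s-})$ over the times $s\le t$ of jumps along edges of $\Ce_{s-}$. These jumps have rate one. Hence
\[
W_t:=\Pi_t\exp\Big\{-\int_0^t\frac{\Lap_s\Phi_s}{\Phi_s}(X_s)\,\dd s\Big\}
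\]
is a positive local martingale. It equals one up to time $\sigma$, so $\sup_tW_t\le{\rm e}^b$ with conditional probability at least $1-{\rm e}^{-b}$. By telescoping,
\[
\log\Phi_t(X_t)=\log\Pi_t+\sum_{0\le s\le t}\big(\log\Phi_s(X_s)-\log\Phi_{s-}(Y_s)\big).
\]
The total variation of $a(\cdot)$ after $t_*$ is at most $\bar a$. So the last sum is at most $2\theta\bar a(V_t+U)$ in absolute value, and $|\log\Pi_t|\le2\theta\bar aV_t+2$. On the event $\sup_tW_t\le{\rm e}^b$ we get
\[
\mp\theta\int_0^t\langle\Lap_sF_s/\Phi_s,\dd\lambda_s\rangle\le b+2+2\theta\bar aV_t .
\]
Use both signs and the bound $|1/\Phi_s-1|\le2\theta\bar aU$.
\end{proof}

The next two lemmas hold for any reinforcement.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:lip}
It is likely that $\lambda_t(u)\le3\lambda_t(v)+L^3|u-v|$ for all $t\ge0$ and all $u,v\in B(z,3N)$.
\end{lemma}
\end{mdframed}
\begin{proof}
Let $r=|u-v|\ge1$. Let $\Gamma$ be the Green function of $\Delta$ with zero values outside $B(v,C_0r)$, and put $F=2\Gamma(v,\cdot)-\Gamma(u,\cdot)$. Then
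\[
\Delta F=\delta_u-2\delta_v+\nu ,
\]
where $\nu$ is twice the exit distribution from $v$ minus the exit distribution from $u$. Lemma~\ref{le:boxes}(b) gives $\nu\ge0$. By Lemma~\ref{le:boxes}(a), both $\sup|F|$ and $\sum_e(\nabla_eF)^2$ are at most $U:=CL$. The Cauchy--Schwarz inequality then gives $\sum_e|\nabla_eF|\le CLr$.

The difference $\Lap_sF-\Delta F$ involves only uncrossed edges. By \eqref{eq:clock},
\[
\int_0^t\langle|\Lap_sF-\Delta F|,\dd\lambda_s\rangle\le\sum_e\xi_e|\nabla_eF|\le CL^2r .
\]
Also $V_t\le U+\sum_e|\nabla_eF|\le CLr$. Apply Lemma~\ref{le:mart} with $t_*=0$, $\bar a=1$, $\theta=1/(10U)$ and $b=20L$. With $I=\lambda_t(u)+\sum_y\nu(y)\lambda_t(y)$, it gives
\[
I-2\lambda_t(v)\le\tfrac15\big(I+2\lambda_t(v)\big)+CL^2r .
\]
Hence $\lambda_t(u)\le I\le3\lambda_t(v)+CL^2r$. Take a union bound over the at most $CN^4$ pairs $(u,v)$.
\end{proof}

Let $\Res_t$ denote effective resistance in $\Tr_t$ with unit conductances. A path with large local times has small resistance.

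\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:tube}
For every $t$ and every path $(x_0,\dots,x_n)$ of $\Tr_t$ in $B(z,N)$,
\[
\Res_t(x_0,x_n)\le CL^4\Big(1+\sum_{l=0}^n\frac1{1+\lambda_t(x_l)}\Big).
\]
\end{lemma}
\end{mdframed}
\begin{proof}
For $y$ on the path let $q(y)=\min\{\lfloor\lambda_t(y)/(2L^3)\rfloor,2N\}$. By Lemma~\ref{le:lip}, the function $\lambda_t$ lies between $\lambda_t(y)/6$ and $4\lambda_t(y)$ on $B(y,q(y))$. If $q(y)\ge1$ the lower bound exceeds $20L$, so by \eqref{eq:clock} all edges of this box have been crossed. Its points are then within resistance $CL$ of each other, by Lemma~\ref{le:boxes}(a). This proves the claim if $q(y)=2N$ for some $y$.

Otherwise cut the path into consecutive pieces, where a piece starting at $y$ has $\max\{q(y),1\}$ steps, except that the last piece may be shorter. The endpoints of each piece are within resistance $CL$. Each piece but the last contributes at least $c/L^3$ to the sum. The triangle inequality for resistances concludes the proof.
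\end{proof}

\section{Local times are almost harmonic on the trace}\label{se:harm}
\subsection{Planar networks with bounded resistance}
In this subsection $A$ is a finite connected subgraph of $G$, and $Z\subset G$ is a set of vertices which meets $A$. Sums over vertices are restricted to $A$, and harmonicity refers to $A$. Let $\En(f)=\sum_{e\in A}(\nabla_ef)^2$.

Let $g$ be the Green function of the Laplacian of $A$ with zero values on $Z$, extended by zero outside $A$. Thus $g(y,y)=\Res(y,Z)$. We use Rayleigh monotonicity and the following standard facts \cite[Chapter 2]{LP16}:
\begin{equation}\label{eq:standard}
f(y)^2\le\Res(y,Z)\,\En(f)\ \text{ if }f|_Z=0,
\qquad
|g(x,y)-g(x,y')|\le\Res(y,y').
\end{equation}
Throughout the subsection we assume that
\begin{equation}\label{eq:resM}
\Res(y,Z)\le2M\qquad\text{for all }y\in A .
\end{equation}

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:mean}
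Let $y\in A$ and let $q\ge1$ be an integer.

\noindent a) Suppose that at each $w\in A$ with $|w-y|<q$, the function $\psi$ vanishes if $w\in Z$ and is harmonic if $w\notin Z$. Then $\psi(y)^2\le CMq^{-2}\sum_{B(y,q)}\psi^2$.

\noindent b) If $B(y,q)\cap Z=\emptyset$ and $h\ge0$ is harmonic on $B(y,q)$, then $h(y)\le CMq^{-2}\sum_{B(y,q)}h$.
\end{lemma}
\end{mdframed}
\begin{proof}
a) Let $\phi(w)=(1-|w-y|/q)_+$. Summation by parts gives $\sum_e\nabla_e\psi\,\nabla_e(\phi^2\psi)=0$. Therefore
\[
\En(\phi\psi)=\sum_{\{w,w'\}\in A}\psi(w)\psi(w')\big(\phi(w)-\phi(w')\big)^2\le2q^{-2}\sum_{B(y,q)}\psi^2 .
\]
Now apply \eqref{eq:standard} to $\phi\psi$.

b) Put $d(w)=q+1-|w-y|$, and let $w$ maximise $d^2h$ over $B(y,q)\cap A$. It suffices to show that $d(w)^2h(w)\le CM\sum_{B(y,q)}h$. This is clear if $d(w)\le3$. Otherwise $h\le4h(w)$ on $B(w,\lfloor d(w)/2\rfloor)$, and part a) gives $h(w)^2\le CMd(w)^{-2}h(w)\sum_{B(y,q)}h$.
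\end{proof}

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:energy}
Let $\varphi$ vanish on $Z$, and let $b\ge0$ and $m\ge1$. Suppose that a path of $A$ inside $B(y,m)$ joins $\{\varphi\le b\}$ to $\{\varphi\ge b+H\}$. Then the edges of $A$ in $B(y,2m)$ contribute at least $cH^2/M^2$ to $\En(\varphi)$.
\end{lemma}
\end{mdframed}
\begin{proof}
Call this contribution $\En_0$. Cut $[b,b+H]$ into $p=800M$ intervals of length $w=H/p$. If $\varphi$ changes by more than $w/4$ along some edge of the path, we are done. Otherwise $\varphi$ takes, on the path, a value in the middle half of each interval.

Let $\chi_j$ be the $(4/w)$-Lipschitz function which equals one on the middle half of the $j$-th interval and vanishes outside that interval. Let $\phi(x)=\min\{1,(2-|x-y|/m)_+\}$. Each function $\phi\,\chi_j(\varphi)$ vanishes on $Z$ and equals one somewhere, so its energy is at least $1/(2M)$. At any vertex at most one $\chi_j(\varphi)$ is nonzero, and $B(y,2m)$ has at most $50m^2$ edges. Summing over $j$ gives
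\[
400=\frac p{2M}\le\sum_j\En\big(\phi\,\chi_j(\varphi)\big)\le\frac{64}{w^2}\En_0+200 .
\]
Hence $\En_0\ge w^2$.
\end{proof}

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:add}
Add to $A$ an edge $f=\{u,v\}$ with $u\in A$, and let $g'$ be the new Green function. There is a function $\psi_f\colon A\to[-1,1]$, vanishing on $Z$ and harmonic off $Z\cup\{u,v\}$, such that for $y\in A$
\[
|g'(y,v)-g(y,u)|\le3M|\psi_f(y)|,\qquad \psi_f(y)^2\le g(y,y)-g'(y,y).
\]
If $u,v\in Z$, then $\psi_f=0$.
\end{lemma}
\end{mdframed}
\begin{proof}
If $v\notin A\cup Z$, then $v$ is a new leaf, no current flows through $f$, and we take $\psi_f=0$. Otherwise put $\psi=g(u,\cdot)-g(v,\cdot)$. The maximum principle gives $\psi(v)\le\psi\le\psi(u)$ and $\psi(v)\le0\le\psi(u)\le2M$. Let $\psi_f=\psi/(1+\psi(u)-\psi(v))$. The rank-one update formula reads
\[
g'(y,w)=g(y,w)-\psi_f(y)\psi(w).
\]
Taking $w=y$ gives the second inequality. Taking $w=v$ gives $g'(y,v)-g(y,u)=-(1+\psi(u))\psi_f(y)$, and hence the first.
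\end{proof}

\subsection{The growing trace}
Fix a deterministic set $Z_0\ni0$ with $G\setminus Z_0\subset B(z,N)$. Fix a stopping time $t_*$ such that
\[
a(t)\le L^{-50}\qquad\text{for all }t\ge t_* ,
\]
and define
\[
\zeta:=\inf\{t\ge t_*\colon\Res_t(y,Z_0)>2M\text{ for some }y\in\Ra_t\}.
\]
Consider a path $\pi=(x_0,\dots,x_n)$ in $B(z,N)$, with $n\ge0$. Consider also a box $B\supset\pi$ with centre in $B(z,N)$ and radius $r\in[1,3N]$, and put $Z=Z_0\cup B^c$.

Let $g_t$ be the Green function of $\Tr_t$ with zero values on $Z$. Let $\omega_t(y,\cdot)$ be the hitting distribution of $Z$ for simple random walk on $\Tr_t$ started at $y$. For $t\in[t_*,\zeta)$ the pair $(\Tr_t,Z)$ satisfies \eqref{eq:resM}. To each edge $f$ first crossed during $(t_*,\zeta)$ we attach the function $\psi_f$ of Lemma~\ref{le:add}, extended by zero.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:dipoles}
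One has $\sum_f\max_{y\in\pi}|\psi_f(y)|\le CML(n+r)$.
\end{lemma}
\end{mdframed}
\begin{proof}
By Lemma~\ref{le:add} and telescoping, $\sum_f\psi_f(w)^2\le2M$ for every vertex $w$. Only edges touching $B$ contribute, and these are within distance $2r$ of $\pi$. Those touching $\pi$ contribute at most $4(n+1)$.

Let $q\le2r$ be a power of two, and consider the edges whose distance from $\pi$ lies in $[q,2q)$. There are at most $Cq(n+q)$ of them. There are also at most $Cq(n+q)$ vertices within distance $q$ of $\pi$. Summing Lemma~\ref{le:mean} a) over these edges,
\[
\sum_f\max_{y\in\pi}\psi_f(y)^2\le\frac{CM}{q^2}\sum_{w\colon{\rm dist}(w,\pi)\le q}\ \sum_f\psi_f(w)^2\le\frac{CM^2(n+q)}q .
\]
By Cauchy--Schwarz they contribute at most $CM(n+q)$. There are at most $CL$ values of $q$.
\end{proof}

Suppose that to each pair $(\pi,B)$ we have assigned an adapted, right-continuous, piecewise constant process $(\mu_t)$ of signed measures on $\pi\cap\Ra_t$, with $\sum_y|\mu_t(y)|\le2K$. Let $J_t$ be the number of its changes up to time $t$. Write $\mu_t\omega_t=\sum_y\mu_t(y)\omega_t(y,\cdot)$.

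\begin{mdframed}[style=Aux]
\begin{proposition}\label{pr:harm}
It is likely that, for all pairs $(\pi,B)$ and all $t\in[t_*,\zeta)$,
\[
\Big|\int_{t_*}^t\langle\mu_s-\mu_s\omega_s,\dd\lambda_s\rangle\Big|
\le L^{-18}\Big(n+r+J_t+\int_{t_*}^t\langle|\mu_s|+|\mu_s\omega_s|,\dd\lambda_s\rangle\Big).
\]
\end{proposition}
\end{mdframed}
\begin{proof}
Let $F_s=\sum_y\mu_s(y)g_s(y,\cdot)$ for $s\in[t_*,\zeta)$, and let $F_s=0$ otherwise. On this interval $\Lap_sF_s=\mu_s\omega_s-\mu_s$. Moreover $|F_s|\le U:=4KM=4L^{11}$.

The time $t_*$ and each change of $\mu$ contribute at most $2U$ to $V_t$. By Lemma~\ref{le:add}, the first crossing of $f$ contributes in addition at most $6KM\max_\pi|\psi_f|$. Lemma~\ref{le:dipoles} gives $V_t\le CL^{21}(n+r+J_t)$.

The claimed inequality now follows from Lemma~\ref{le:mart} with $\bar a=L^{-50}$, $\theta=L^{20}$ and $b=2n+20L$. There are at most $CN^54^n$ pairs with a path of $n$ steps, so the total failure probability is at most $C{\rm e}^{-15L}$.
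\end{proof}

We use two assignments. The second appears in Section~\ref{se:res}. For the first, let $i(s)$ be the largest $i$ such that $x_0,\dots,x_i\in\Ra_s$, and call $x_{i(s)}$ the \emph{tip} of $\pi$. Take $\mu_s=\delta_{x_{i(s)}}$, with $\mu_s=0$ until $x_0$ is visited. Define
\[
\Theta_t(\pi):=\int_{t_*}^t\langle\mu_s,\dd\lambda_s\rangle,\qquad
\Omega_t(\pi):=\int_{t_*}^t\langle\mu_s\omega_s,\dd\lambda_s\rangle .
\]
Since $J_t\le n+1$, Proposition~\ref{pr:harm} gives, for $t\in[t_*,\zeta)$,
\begin{equation}\label{eq:tip}
|\Theta_t(\pi)-\Omega_t(\pi)|\le L^{-17}\big(n+r+\min\{\Theta_t(\pi),\Omega_t(\pi)\}\big).
\end{equation}
Suppose that $\pi$ is ancestral, that $x_n\in\Ra_t$, and that $x_1,\dots,x_n\notin\Ra_{t_*}$. Then \eqref{eq:clock} shows that
\begin{equation}\label{eq:anc}
\Theta_t(\pi)=\xi(\pi)+\lambda_t(x_n)-\lambda_{t_*}(x_0).
\end{equation}

\section{The resistance of the trace}\label{se:res}
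We keep the setting of the previous subsection and show that the time $\zeta$ never comes.

\begin{mdframed}[style=Aux]
\begin{proposition}\label{pr:res}
Suppose that $\Ra_{t_*}\subset Z_0$. It is likely that $\Res_t(y,Z_0)\le M$ for all $t$ and all $y\in\Ra_t$.
\end{proposition}
\end{mdframed}
\begin{proof}
We first define the second assignment. For a path $\pi=(x_0,\dots,x_n)$ put
\[
w_s(l):=2^{-\lfloor\log_2(1+\lambda_s(x_l))\rfloor},
\qquad\text{so that}\qquad
\frac1{1+\lambda_s(x_l)}\le w_s(l)\le\min\Big\{1,\frac2{1+\lambda_s(x_l)}\Big\}.
\]
Let $i=i(s)$. If $x_0$ is unvisited, or if $\sum_{l\le i}w_s(l)<K$, put $\mu_s^+=\mu_s^-=0$. Otherwise let $\kappa$ be the largest index with $\sum_{l=\kappa}^iw_s(l)\ge K$. This sum is then at most $K+1$. Put
\[
\mu_s^+:=\sum_{l=\kappa}^iw_s(l)\,\delta_{x_l},\qquad
\mu_s^-:=\frac12\Big(\sum_{l=\kappa}^iw_s(l)\Big)\delta_{x_i}.
\]
In both cases let $\mu_s=\mu_s^+-\mu_s^-$. We work on the events of Lemmas~\ref{le:weights} and~\ref{le:lip}, and on the event of Proposition~\ref{pr:harm} for this assignment. The rest of the argument is deterministic.

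Suppose that the bound first fails at time $t^\circ$. Resistances decrease when edges are added, so at this time the walk enters a new vertex $x$ with $M<\Res_{t^\circ}(x,Z_0)\le M+1$. In particular $t_*<t^\circ<\zeta$.

\smallskip
\noindent\textbf{Step 1: choice of a level.}
Let $\varphi$ be the Green function of $\Tr_{t^\circ}$ with pole $x$ and zero values on $Z_0$. It changes by at most one along each edge of the trace, and $\En(\varphi)=\varphi(x)\in(M,M+1]$. For $1\le j\le L^2$ define
\[
S_j:=\{y\in\Ra_{t^\circ}\colon\varphi(y)\ge jH\}\subset G\setminus Z_0 .
\]
These sets contain $x$. By the maximum principle they are connected in $\Tr_{t^\circ}$.

Let $D_j=1+\max_{y\in S_j}|y-x|$. Let $m_j$ be the largest number of vertices of an ancestral path in $S_j$. Both sequences are nonincreasing, and $1\le D_jm_j\le27{\rm e}^{3L}$. Hence there is $j\le L^2-3$ with $D_jm_j\le2D_{j+3}m_{j+3}$. Fix such a $j$ and put $m=m_{j+2}$. Then
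\[
D_j\le2D_{j+3},\qquad m_{j+1}\le2m .
\]

\smallskip
\noindent\textbf{Step 2: there is a long ancestral path.}
Since $\varphi(0)=0$, each $y\in S_{j+3}$ has an ancestor outside $S_{j+2}$ within $m$ steps. In particular $m\ge H$. By Lemma~\ref{le:energy}, the box $B(y,2m)$ carries energy at least $cH^2/M^2=cL^{-4}$.

The set $S_{j+3}$ is connected, so it contains a point at each of the distances $0,5m,10m,\dots$ from $x$ which are smaller than $D_{j+3}$. This gives at least $D_{j+3}/(5m)$ disjoint boxes of the above kind. The total energy is at most $M+1$, and therefore
\begin{equation}\label{eq:Dm}
D_j\le CL^{13}m .
\end{equation}
Take an ancestral path with $m$ vertices in $S_{j+2}$, and extend it backwards for as long as it stays in $S_{j+1}$. We obtain an ancestral path $\pi=(x_0,\dots,x_n)$ in $S_{j+1}$ such that
\begin{equation}\label{eq:path}
n<2m,\qquad\varphi(x_0)<(j+1)H+1,\qquad\varphi(x_i)\ge(j+2)H\ \text{ for }i>n-m .
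\end{equation}
We use the box $B=B(x,D_j)$, and we put $Z=Z_0\cup B^c$. Let $t\le t^\circ$ be the hitting time of $x_n$. Note that $x_0$ is first visited after $t_*$.

\smallskip
\noindent\textbf{Step 3: $\mu_s\omega_s\ge0$ for $s\le t$.}
The function $f=\min\{(\varphi-jH)_+,H\}/H$ vanishes on $Z$ and equals one on $S_{j+1}$. Its energy satisfies
\[
\En(f)\le\frac1H\sum_e\nabla_ef\,\nabla_e\varphi=\frac{f(x)}H=\frac1H .
\]
By \eqref{eq:standard} and monotonicity, $\Res_s(x_i,Z)\ge H$ for $i=i(s)$.

Suppose that $\mu_s^+\ne0$, and let $\kappa\le l\le i$. Lemma~\ref{le:tube} gives $\Res_s(x_l,x_i)\le CL^4(K+2)\le H/2$. By \eqref{eq:standard}, simple random walk on $\Tr_s$ started at $x_l$ hits $x_i$ before $Z$ with probability
\[
\frac{g_s(x_i,x_l)}{g_s(x_i,x_i)}\ge1-\frac{\Res_s(x_l,x_i)}{\Res_s(x_i,Z)}\ge\frac12 .
\]
Thus $\omega_s(x_l,\cdot)\ge\frac12\omega_s(x_i,\cdot)$, and so $\mu_s\omega_s\ge0$.

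\smallskip
\noindent\textbf{Step 4: contradiction.}
Let $I^\pm=\int_{t_*}^t\langle\mu^\pm_s,\dd\lambda_s\rangle$. Since $\lambda_t(x_n)=0$, Lemma~\ref{le:lip} gives $\lambda_t\le2L^3N$ on $\pi$. So each weight $w_s(l)$ changes at most $CL$ times, which gives $J_t\le CLm$. For the same reason,
\[
I^+\le\sum_{l=0}^n2\log\big(1+\lambda_t(x_l)\big)\le CLm .
\]
Proposition~\ref{pr:harm}, Step 3 and \eqref{eq:Dm} now give
\begin{equation}\label{eq:upper}
I^-\le2I^++2L^{-18}(n+D_j+J_t)\le CLm .
\end{equation}

On the other hand, suppose that $s\le t$ and $i=i(s)>n-m$. By \eqref{eq:standard} and \eqref{eq:path},
\[
\Res_s(x_0,x_i)\ge\Res_{t^\circ}(x_0,x_i)\ge H-1 .
\]
Lemma~\ref{le:tube} then gives $\sum_{l\le i}w_s(l)\ge cL^3\ge K$. Hence $\mu_s^-$ puts mass at least $K/2$ on the tip. By \eqref{eq:clock} and Lemma~\ref{le:weights},
\[
I^-\ge\frac K2\sum_{i=n-m+1}^{n-1}\xi_{\{x_i,x_{i+1}\}}\ge\frac{L^2(m-1)}{200}.
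\]
For large $L$ this contradicts \eqref{eq:upper}.
\end{proof}

\section{Proofs of the shape theorems}
In this section $G=\Z^2$ and $z=0$, so that $\sigma=0$.

\subsection{Proof of Proposition~\ref{pr:coupling}}
For later use we allow a general starting time $t_*$. Put
\[
\delta_*:=\max_y\lambda_{t_*}(y)+\max_{y\in\Ra_{t_*}}T(y).
\]
This vanishes if $t_*=0$.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:compare}
Let $Z_0=\{0\}\cup B(0,N)^c$. It is likely that, for all $t\in[t_*,\zeta)$ with $\rho_t<N$, the bounds \eqref{eq:compare} hold with $\delta=L^{-13}(1+\rho_t)+2\delta_*$.
\end{lemma}
\end{mdframed}
\begin{proof}
Let $r=1+\rho_t$ and $B=B(0,r)$. Up to time $t$ the trace meets $Z$ only at $0$. So for every path $\pi$ in $B$ that starts in $\Ra_{t_*}$,
\[
\Omega_t(\pi)=\lambda_t(0)-\lambda_{t_*}(0)\le L^3r .
\]
The inequality is Lemma~\ref{le:lip}, applied with an unvisited vertex $v$ at distance $r$ from $0$.

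Let $x\in\Ra_t$. Let $\pi$ be the ancestral path from $0$ to $x$, taken from its last vertex in $\Ra_{t_*}$ onwards. By \eqref{eq:anc},
\[
\Theta_t(\pi)\ge T(x)+\lambda_t(x)-\delta_* .
\]
By Lemma~\ref{le:weights} the number of steps of $\pi$ is at most $100(\Theta_t(\pi)+\delta_*)+10L$. Inserting this in \eqref{eq:tip} gives $\Theta_t(\pi)\le\lambda_t(0)+CL^{-14}r+\delta_*$. Hence
\begin{equation}\label{eq:one}
T(x)+\lambda_t(x)\le\lambda_t(0)+\delta\qquad\text{for }x\in\Ra_t .
\end{equation}

Now let $x\in\Z^2$ be arbitrary. Take a path of weight $T(x)$ from $0$ to $x$. Let $\pi$ be its longest initial part with all vertices in $\Ra_t$, and let $y$ be the endpoint of $\pi$. While a vertex other than $x$ is the tip, the next edge of the path is uncrossed. So \eqref{eq:clock} gives $\Theta_t(\pi)\le T(x)+\lambda_t(x)$. Also $\xi(\pi)=T(y)\le40Lr$, so $\pi$ has at most $CLr$ steps. By \eqref{eq:tip},
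\begin{equation}\label{eq:two}
\lambda_t(0)\le\Omega_t(\pi)+\delta_*\le T(x)+\lambda_t(x)+\delta\qquad\text{for }x\in\Z^2 .
\end{equation}
Since $\lambda_t$ is nonnegative and vanishes off $\Ra_t$, \eqref{eq:one} and \eqref{eq:two} imply \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:coupling}]
Take $L=\lfloor a^{-1/50}\rfloor$, $N=\lfloor{\rm e}^L\rfloor$ and $t_*=0$. Proposition~\ref{pr:res} gives $\zeta=\infty$, so Lemma~\ref{le:compare} applies whenever $\rho_t<N$. For small $a$ we have $L^{-13}\le a^{1/4}$, $N>\exp(a^{-1/60})$ and $C{\rm e}^{-10L}\le\exp(-a^{-1/60})$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:shape}}
It remains to express $\lambda_t(0)$ in terms of the number of steps. Let $q_j$ be the total jump rate during $[\tau_j,\tau_{j+1})$. The variables $E_j=q_j(\tau_{j+1}-\tau_j)$ are i.i.d.\ exponential(1).

Assume that $A_n\to\infty$. For each $\eta>0$ there is almost surely a finite $Q\ge1$ such that, for all $x$, all $r\ge1$ and all $n$,
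\begin{equation}\label{eq:Q}
\big|T(x)-\|x\|\big|\le\eta|x|+Q,\qquad
\sum_{e\cap B(0,r)\ne\emptyset}\xi_e\le Qr^2,\qquad
\Big|\sum_{j<n}a_jE_j-A_n\Big|\le\eta A_n+Q .
\end{equation}
This follows from Theorem~\ref{th:CD} and the strong law of large numbers. For the last bound we use Kolmogorov's criterion, which applies because $\sum_ja_j^2/A_{j+1}^2<\infty$.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:time}
Let $\eta$ be small. Suppose that \eqref{eq:Q} holds, and that \eqref{eq:compare} holds at $t=\tau_n$ with $\delta=\eta(1+\rho_t)$. If $A_n$ exceeds a constant depending only on $\eta$ and $Q$, then $\mathcal A_n(C\eta)$ holds.
\end{lemma}
\end{mdframed}
\begin{proof}
Put $s=\lambda_t(0)$. Each $x\in\Ra_t$ satisfies $\|x\|\le s+2\eta(1+\rho_t)+Q$. Hence $1+\rho_t\le C(s+Q)$. Both $(s-T(x))_+$ and $(s-\|x\|)_+$ vanish for $|x|>C(s+Q)$. It follows that
\begin{equation}\label{eq:cone}
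\max_{x\in\Ra_t}\|x\|\le s+C(\eta s+Q),\qquad
\sup_x\big|\lambda_t(x)-(s-\|x\|)_+\big|\le C(\eta s+Q).
\end{equation}
The integral of $(s-\|x\|)_+$ over $\R^2$ is $\area(\Sh)s^3/3$.

The difference $4-q_j$ is nonnegative and at most the number of uncrossed edges at $X_{\tau_j}$. So \eqref{eq:clock} gives
\[
0\le4\sum_x\lambda_t(x)-\sum_{j<n}a_jE_j\le\sum_{e\cap\Ra_t\ne\emptyset}\xi_e\le CQ(s+Q)^2 .
\]
Summing \eqref{eq:cone} over $x$, we obtain
\[
\Big|A_n-\tfrac43\area(\Sh)s^3\Big|\le\eta A_n+C(\eta s+Q)(s+Q)^2 .
\]
For large $A_n$ this forces $s\ge Q/\eta$, and then $|s-r_n|\le C\eta r_n$. Now \eqref{eq:cone} gives the outer inclusion and the local time profile. The inner inclusion follows because $\lambda_t(x)>0$ implies $x\in\Ra_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shape}]
Take $\eta=c\eps$, where we may assume $\eps\le1$. When $a_j\equiv a$, the last bound in \eqref{eq:Q} follows from $|\sum_{j<n}(E_j-1)|\le\eta n+Q$. So there is a deterministic $Q$, independent of $a$, for which \eqref{eq:Q} holds with probability at least $1-\eps/2$. Combine Proposition~\ref{pr:coupling} with Lemma~\ref{le:time}, using $\rho_{\tau_n}\le n$ and $A_n=an\ge C_\eps$.
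\end{proof}

\subsection{Proof of Theorem~\ref{th:growing}}
At early times the reinforcement need not be strong, so we first show that the early trace gets buried. For each large integer $L$ put $N=\lfloor{\rm e}^L\rfloor$ and $R=\lfloor N^{1/10}\rfloor$. We use a bounded number of likely events for each $L$. By the Borel--Cantelli lemma, almost surely they all hold for all large $L$.

The range is unbounded. Indeed $\sum_x\lambda_{\tau_n}(x)\ge\frac14\sum_{j<n}a_jE_j\to\infty$, while Lemma~\ref{le:lip} would bound this sum if the range were bounded. Let $t_1$ and $t_2$ be the first times at which $\rho_t=R$ and $\rho_t=R^4$, respectively. At least $R$ jumps occur by time $t_1$. Hence $a(t)\le(\log R)^{-60}\le L^{-50}$ for $t\ge t_1$.

First take $t_*=t_1$ and $Z_0=B(0,R)\cup B(0,N)^c$. By Proposition~\ref{pr:res}, all resistances to $Z_0$ stay at most $M$. Let $\pi$ be the part of the ancestral path of $X_{t_2}$ strictly after its last vertex in $B(0,R)$. It has $n\ge R^4/2$ steps, and $\Theta_{t_2}(\pi)\ge n/100$ by \eqref{eq:anc}. Applying \eqref{eq:tip} with $B=B(0,R^4)$, we get
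\[
\sum_{y\in B(0,R)}\lambda_{t_2}(y)\ge\Omega_{t_2}(\pi)\ge cR^4 .
\]
So $\lambda_{t_2}\ge cR^2$ at some point of $B(0,R)$. By Lemma~\ref{le:lip}, $\lambda_{t_2}>20L$ on the whole of $B(0,R)$. All edges of this box have therefore been crossed by time $t_2$.

Let $t\ge t_2$ with $\rho_t<N$, and let $y\in\Ra_t$. The unit current from $y$ to $B(0,R)$ has energy at most $M$, and it uses no edge inside the box. By Lemma~\ref{le:boxes}(a) and convexity, it can be continued inside the box to $0$ at a cost of at most $CL$. Hence $\Res_t(y,0)\le2M$.

Now take $t_*=t_2$ and $Z_0=\{0\}\cup B(0,N)^c$. We have just shown that $t<\zeta$ whenever $t\ge t_2$ and $\rho_t<N$. Lemmas~\ref{le:weights} and~\ref{le:lip} give $\delta_*\le CL^3N^{2/5}$. By Lemma~\ref{le:compare}, the bounds \eqref{eq:compare} hold with $\delta=2L^{-13}(1+\rho_t)$ whenever $N^{1/2}\le\rho_t<N$.

As $L$ varies, these intervals cover all large values of $\rho_t$. So Lemma~\ref{le:time} gives $\mathcal A_n(\eps)$ for all large $n$. Finally $r_n\to\infty$, so every vertex has infinite total local time and is visited infinitely often. \hfill$\qed$

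\section{Proof of Theorem~\ref{th:range}}
After the first jump, each step uses a new edge with conditional probability at most $3a$. Hence $\E^{(a)}|\Ra_{\tau_n}|\le5$ for $n\le1/a$. Assume that $n>1/a$, and set
\[
L=\lfloor a^{-1/50}\rfloor,\qquad N=\lfloor\min\{n^{1/3},{\rm e}^L\}\rfloor,\qquad t_*=0 .
\]
For $|z|>N$ take $B=B(z,N)$ and $Z_0=B^c$. Call $z$ \emph{good} if the likely events of Sections~\ref{se:local}--\ref{se:res} hold for these parameters.

Suppose that $z$ is good and that $z\in\Ra_t$. Let $\pi$ consist of the last $\lfloor N/2\rfloor$ steps of its ancestral path. By \eqref{eq:anc}, Lemma~\ref{le:weights} and \eqref{eq:tip}, we have $\Omega_t(\pi)\ge cN$. For each $w\in Z_0$ the function $\omega_s(\cdot,w)$ is harmonic in $B$. So Lemma~\ref{le:mean} b) gives
\[
\omega_s(x_{i(s)},\cdot)\le\frac{CM}{N^2}\sum_{y\in B\cap\Ra_s}\omega_s(y,\cdot).
\]
Integrate against $\dd\lambda_s$. Then apply \eqref{eq:tip} to each one-point path $(y)$, for which $\Theta_t=\lambda_t(y)$. This gives
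\begin{equation}\label{eq:average}
cN\le\Omega_t(\pi)\le\frac{CM}{N^2}\sum_{y\in B}\big(2\lambda_t(y)+L^{-17}N\big).
\end{equation}
Since $M=L^9$, we conclude that $\sum_{y\in B(z,N)}\lambda_t(y)\ge cN^3/M$. Sum this over the good $z\in\Ra_t$ and use $\sum_y\lambda_t(y)=at$. We find that $\Ra_t$ has at most $CMat/N$ good vertices.

The event $\{\sigma\le\tau_n\}$ belongs to $\F_\sigma$. Hence the expected number of $z\in\Ra_{\tau_n}$ with $|z|>N$ which are not good is at most
\[
C{\rm e}^{-10L}\sum_z\P^{(a)}\big(\Ra_{\tau_n}\cap B(z,C_1N)\ne\emptyset\big)
\le C{\rm e}^{-10L}N^2\,\E^{(a)}|\Ra_{\tau_n}|\le\tfrac12\E^{(a)}|\Ra_{\tau_n}| .
\]
After the first jump the total rate is at least one, so $\E^{(a)}\tau_n\le1/a+n\le2n$. Since $Ma\le1$,
\[
\E^{(a)}|\Ra_{\tau_n}|\le CN^2+\frac{CMan}N\le Cn^{2/3}+Cn{\rm e}^{-L}.
\]
For small $a$ we have $C{\rm e}^{-L}\le\exp(-a^{-1/60})$. \hfill$\qed$

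\section{Proof of Theorem~\ref{th:ladder}}\label{se:ladder}
Write $\bar x$ for the first coordinate of $x$, and call $\{\bar x=j\}$ column $j$. Give a crossed horizontal edge the sign $+1$ or $-1$ according to whether it was first crossed to the right or to the left. Let $\Sigma_t$ be the sum of the signs at time $t$. Then
\begin{equation}\label{eq:sellke}
a\bar X_t+(1-a)\Sigma_t
\end{equation}
has zero drift at every instant. Along the jump times it is a martingale with bounded increments, so almost surely it does not tend to $+\infty$. We show that $\Sigma_t\to+\infty$ almost surely on $\{\bar X_t\to+\infty\}$.

Let $L=\lceil C\log k\rceil$ with $C$ large. Put $L'=L^{30}$ and $R=kL'$, and assume that $a\le(L')^{-50}$. Block $i$ consists of the columns from $iR$ to $(i+1)R$, and it has $kR$ horizontal edges. Let $t_i$ be the hitting time of column $(i+1)R$.

\begin{mdframed}[style=Aux]
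\begin{lemma}\label{le:block}
Call block $i$ \emph{bad} if $t_i<\infty$ and, at time $t_i$, the sum of the signs in the block minus the number of its uncrossed horizontal edges is less than $kRL^{-10}$. Let $p=C_1+1$. For $i\ge p$, block $i$ is bad with conditional probability at most $C{\rm e}^{-8L}$ given $\F_{t_{i-p}}$.
\end{lemma}
\end{mdframed}
\begin{proof}
Take $t_*=0$ and $z'=((i+1)R,0)$. We use the following likely events.
\begin{itemize}
\item Those of Sections~\ref{se:local}--\ref{se:res} with parameters $(L',R,z')$ in place of $(L,N,z)$, and with $Z_0=\{\bar x\le iR\}\cup\{\bar x>(i+1)R\}$. We use \eqref{eq:tip} only for these parameters, with the box $B(z',R)$.
\item For each column $j$ of the block, those with parameters $(L,2k,(j,0))$ and $Z_0=B((j,0),2k)^c$.
\item That of Lemma~\ref{le:weights} with parameters $(2L,R,z')$. This is allowed since $R\le{\rm e}^{2L}$.
\end{itemize}
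None of the corresponding sets $\U$ is entered before $t_{i-p}$. So the conditional probability that $t_i<\infty$ and one of these events fails is at most $C{\rm e}^{-8L}$. Suppose that they all hold and that $t=t_i<\infty$.

Let $iR+2k\le j\le(i+1)R-kL^{13}$, and put $d=(i+1)R-j$. Let $\pi$ be the ancestral path of $X_t$, taken from its last vertex in column $j$ onwards. It has at least $d$ steps. So \eqref{eq:anc} and \eqref{eq:tip} give $\Omega_t(\pi)\ge cd$.

For $s\le t$, every path of $\Tr_s$ from the tip to $Z$ passes through column $j$. Hence the value of $\omega_s(\cdot,w)$ at the tip is at most its maximum over the visited part of column $j$. Bound this maximum by Lemma~\ref{le:mean} b) with $q=k$, using the resistance bound $L^9$ provided by the second family of events. As in \eqref{eq:average}, we obtain
\[
cd\le\frac{CL^9}{k^2}\sum_{|\bar y-j|\le k}\big(2\lambda_t(y)+(L')^{-17}R\big).
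\]
Thus $\lambda_t(y)\ge cdL^{-9}$ for some $y$ with $|\bar y-j|\le k$. Since $d\ge kL^{13}$, Lemma~\ref{le:lip} with parameter $L$ gives
\begin{equation}\label{eq:column}
\lambda_t\ge cdL^{-9}>40L\qquad\text{on the whole of column }j .
\end{equation}
In particular, all edges touching column $j$ have been crossed.

Let $j_0=iR+2k$ and $F(x)=(\bar x-j_0)_+$. Let $\Sigma'_s$ be the sum of the signs to the right of column $j_0$. Since $\Delta F$ is the indicator of column $j_0$, the process
\[
\mathcal M_s:=aF(X_s)+(1-a)\Sigma'_s-\sum_{\bar y=j_0}\lambda_s(y)
\]
is a martingale. Its jumps are bounded by one, and it vanishes up to time $t_{i-p}$.

We have $\lambda_t(X_t)=0$, so Lemma~\ref{le:lip} with parameter $L'$ gives $\lambda_t\le(L')^3R$ on the block. We split the jumps of $\mathcal M$ into repeated crossings and first crossings, and use \eqref{eq:clock} for the latter. This gives
\[
\langle\mathcal M\rangle_t\le2a\cdot kR\cdot(L')^3R+40L\cdot kR\le C(kR)^2L^{-29}.
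\]
By Theorem~\ref{th:Freedman}, outside a further event of conditional probability at most ${\rm e}^{-8L}$, we have $|\mathcal M_t|\le kRL^{-10}$. Together with \eqref{eq:column} for $j=j_0$, this gives $\Sigma'_t\ge ckRL^{-9}$.

At most $3k^2L^{13}=3kRL^{-17}$ horizontal edges of the block are uncrossed or lie to the left of column $j_0$. So the block is not bad.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ladder}]
The event that block $i$ is bad belongs to $\F_{t_i}$. Apply the martingale law of large numbers to each residue class of $i$ modulo $p$. By Lemma~\ref{le:block}, the bad blocks almost surely have upper density at most $C{\rm e}^{-8L}$.

A block $i$ that is not bad contributes at least $kRL^{-10}$ to $\Sigma_t$ at all times $t\ge t_i$. Every block contributes at least $-kR$. On $\{\bar X_t\to+\infty\}$ only finitely many edges to the left of the origin are ever crossed. Hence $\Sigma_t\to+\infty$ on this event, and the process \eqref{eq:sellke} tends to $+\infty$. The event therefore has probability zero. By symmetry, so does $\{\bar X_t\to-\infty\}$.

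Thus some vertex is visited infinitely often. Every step to a given neighbour has conditional probability at least $a/4$, so every vertex is visited infinitely often.
\end{proof}

\section{Appendix}
The first result is the shape theorem of Richardson \cite{Ric73} and of Cox and Durrett \cite{CD81}.

\begin{mdframed}[style=Aux]
\begin{theorem}\label{th:CD}
For i.i.d.\ exponential(1) weights on the edges of $\Z^2$, there is a deterministic norm $\|\cdot\|$ on $\R^2$ such that almost surely $T(x)/\|x\|\to1$ as $|x|\to\infty$. In particular, paths of least weight exist.
\end{theorem}
\end{mdframed}

We also use two standard properties of boxes. On $\Z^2$, read $r/k$ as zero.

\begin{mdframed}[style=Aux]
\begin{lemma}\label{le:boxes}
(a) In the graph induced on a box of radius $r$, the effective resistance between any two vertices is at most $C(\log(2+r)+r/k)$.

\noindent(b) There is an integer $C_0\ge2$ with the following property. If $r\ge1$ and $h\ge0$ satisfies $\Delta h=0$ on $B(v,C_0r)$, then $h\le2h(v)$ on $B(v,r)$.
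\end{lemma}
\end{mdframed}

For squares, (a) is in \cite{CRRST96}. For a rectangle, spread a unit flow uniformly over a column within a square, and then transport it horizontally. On $\Z^2$, (b) follows from the Harnack inequality and the difference estimates in \cite[Section 6.3]{LL10}. On a ladder, first extend $h$ to the plane by reflections.

The last result is Freedman's inequality \cite{Fre75}, in the continuous time form of \cite[Lemma 2.1]{vdG95}.

\begin{mdframed}[style=Aux]
\begin{theorem}\label{th:Freedman}
Let $\mathcal M$ be a martingale with $\mathcal M_0=0$ and jumps bounded by one. For $u,v>0$,
\[
\P\big(|\mathcal M_t|\ge u\text{ and }\langle\mathcal M\rangle_t\le v\text{ for some }t\big)\le2\exp\Big\{-\frac{u^2}{2(u+v)}\Big\}.
\]
\end{theorem}
\end{mdframed}

\begin{thebibliography}{CRRST96}

\bibitem[Bef11]{Bef11} V. Beffara. Habilitation thesis, 2011.

\bibitem[BNPS26]{BNPS26} A. Bou-Rabee, T.-M. Nguyen, Y. Peres and A. Singh. Limit shapes for centrally excited walks. arXiv:2610.10162, 2026.

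\bibitem[BP26]{BP26} A. Bou-Rabee and Y. Peres. Once-reinforced random walk on $\Z^d$ has range exponent at least $d/(d+1)$. arXiv:2610.00090, 2026.

\bibitem[CD81]{CD81} J. T. Cox and R. Durrett. Some limit theorems for percolation processes with necessary and sufficient conditions. \emph{Ann. Probab.} 9, 583--603, 1981.

\bibitem[CKS20]{CKS20} A. Collevecchio, D. Kious and V. Sidoravicius. The branching-ruin number and the critical parameter of once-reinforced random walk on trees. \emph{Comm. Pure Appl. Math.} 73, 210--236, 2020.

\bibitem[CRRST96]{CRRST96} A. K. Chandra, P. Raghavan, W. L. Ruzzo, R. Smolensky and P. Tiwari. The electrical resistance of a graph captures its commute and cover times. \emph{Comput. Complexity} 6, 312--340, 1996.

\bibitem[CT25]{CT25} A. Collevecchio and P. Tarr\`es. Once-reinforced and self-interacting random walks beyond exchangeability. arXiv:2509.04318, 2025.

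\bibitem[Dav90]{Dav90} B. Davis. Reinforced random walk. \emph{Probab. Theory Related Fields} 84, 203--229, 1990.

\bibitem[DGHS21]{DGHS21} A. Dembo, P. Groisman, R. Huang and V. Sidoravicius. Averaging principle and shape theorem for a growth model with memory. \emph{Comm. Pure Appl. Math.} 74, 1453--1492, 2021.

\bibitem[DKL02]{DKL02} R. Durrett, H. Kesten and V. Limic. Once edge-reinforced random walk on a tree. \emph{Probab. Theory Related Fields} 122, 567--592, 2002.

\bibitem[EK26]{EK26} D. Elboim and G. Kozma. Once-reinforced random walk in high dimensions. arXiv:2601.17972, 2026.

\bibitem[FGP09]{FGP09} J. G. Foster, P. Grassberger and M. Paczuski. Reinforced walks in two and three dimensions. \emph{New J. Phys.} 11, 023009, 2009.

\bibitem[Fre75]{Fre75} D. A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 100--118, 1975.

\bibitem[KS18]{KS18} D. Kious and V. Sidoravicius. Phase transition for the once-reinforced random walk on $\Z^d$-like trees. \emph{Ann. Probab.} 46, 2121--2133, 2018.

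\bibitem[KSS21]{KSS21} D. Kious, B. Schapira and A. Singh. Once reinforced random walk on $\Z\times\Gamma$. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 57, 2219--2242, 2021.

\bibitem[LL10]{LL10} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[LP16]{LP16} R. Lyons and Y. Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[OBHB00]{OBHB00} A. Ordemann, G. Berkolaiko, S. Havlin and A. Bunde. Swelling-collapse transition of self-attracting walks. \emph{Phys. Rev. E} 61, R1005, 2000.

\bibitem[Ric73]{Ric73} D. Richardson. Random growth in a tessellation. \emph{Proc. Cambridge Philos. Soc.} 74, 515--528, 1973.

\bibitem[Sel06]{Sel06} T. Sellke. Recurrence of reinforced random walk on a ladder. \emph{Electron. J. Probab.} 11, 301--310, 2006.

\bibitem[vdG95]{vdG95} S. van de Geer. Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes. \emph{Ann. Statist.} 23, 1779--1801, 1995.

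\bibitem[Ver02]{Ver02} M. Vervoort. Reinforced random walks. Unpublished manuscript, 2002.

\end{thebibliography}
\end{document}
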